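\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{exa}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator*{\osc}{osc}

\title{A Wiener criterion for Pucci--Heisenberg operators\\ and the sharp boundary smoothness at characteristic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the bounded open subsets of the Heisenberg group in which fully nonlinear Dirichlet problems have viscosity solutions continuous up to the boundary. The condition is a Wiener test for a capacity built on the fundamental solution of the Pucci--Heisenberg operator. It is necessary and sufficient for every ellipticity ratio, and the first order term need not degenerate at characteristic points. At such points we reduce the test to the horizontal slices of the complement, and we determine exactly which moduli of continuity of the normal guarantee solvability.
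\end{abstract}

\section{Introduction}

We consider, in a bounded open subset $\Omega$ of the Heisenberg group $\Hn$, the Dirichlet problem
\begin{equation}\label{D}
\begin{cases}
G[u]:=F(\xi,D^2_Hu)+H(\xi,\nabla_Hu)=0&\text{in }\Omega,\\
u=\psi&\text{on }\partial\Omega,
\end{cases}
\end{equation}
with $\psi\in C(\partial\Omega)$. Points are written $\xi=(z,t)$, with $z=(x,y)\in\R^{2n}$. The gradient $\nabla_Hu=(X_iu)$ and the symmetrized Hessian $D^2_Hu=(X_iX_ju)_{sym}$ are those of the vector fields
\[
X_i=\partial_{x_i}+2y_i\partial_t,\qquad X_{n+i}=\partial_{y_i}-2x_i\partial_t,\qquad i=1,\dots,n.
\]
For $0<\lambda\le\Lambda$, the Pucci operators on the symmetric matrices $S\in\mathcal S_{2n}$ are
\[
\PP^-(S)=\inf_{\lambda I\le A\le\Lambda I}\bigl(-\tr(AS)\bigr),\qquad
\PP^+(S)=\sup_{\lambda I\le A\le\Lambda I}\bigl(-\tr(AS)\bigr).
\]
We always assume that $F$ and $H$ are continuous, on $\Hn\times\mathcal S_{2n}$ and $\Hn\times\R^{2n}$ respectively, and that
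\begin{gather}
F(\xi,0)=0,\qquad \PP^-(S-S')\le F(\xi,S)-F(\xi,S')\le\PP^+(S-S'),\label{F}\\
|H(\xi,p)|\le K|p|+M.\label{H}
\end{gather}
For uniqueness we add the following condition, where $L$ is a constant and $\varpi$ is a modulus:
\begin{equation}\label{L}
\begin{aligned}
|F(\xi,S)-F(\eta,S)|&\le L|\xi-\eta|\,|S|+\varpi(|\xi-\eta|),\\
|H(\xi,p)-H(\eta,q)|&\le K|p-q|+L|\xi-\eta|\,|p|+\varpi(|\xi-\eta|).
\end{aligned}
\end{equation}

Let $\rho=(|z|^4+t^2)^{1/4}$ and $Q=2n+2$. Cutr\`\i\ and Tchou \cite[Lemma 3.3]{CT} found that
\begin{equation}\label{fund}
\PP^+(D_H^2\rho^{2-\beta})=0\quad\text{in }\Hn\setminus\{0\},\qquad \beta=\frac\Lambda\lambda(Q-1)+1.
\end{equation}
Using radial barriers and the work of Bardi and Mannucci \cite{BM}, they solved \eqref{D} in $C(\overline\Omega)$ in two situations \cite[Theorems 4.1 and 4.5]{CT}. In the first, $H=0$ and every boundary point is touched by an exterior Heisenberg ball. In the second, $\Omega$ is of class $C^2$, there is an exterior Heisenberg ball at each characteristic point, and $H$ vanishes at these points at a prescribed rate. Our aim is to replace these hypotheses by a necessary and sufficient one.

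For the sub-Laplacian a Wiener criterion is classical \cite{NS}, and Hansen and Hueber \cite{HH} studied how regularity depends on the smoothness of the boundary. For linear operators with H\"older coefficients see \cite{LU}. For measurable coefficients, the closest results are the a priori boundary H\"older estimates of Abedin and Tralli \cite{AT}. They hold under an exterior ball containment condition, or under an exterior density condition when $\Lambda/\lambda<(Q+3)/(Q+1)$. In the Euclidean fully nonlinear case, Lee and Lee \cite{LL} introduced a capacity given by the height of a potential. They proved the sufficiency of a Wiener condition and a partial converse. Our local capacities are of the same kind as theirs.

Our main result, Theorem \ref{main}, says that \eqref{D} has a solution in $C(\overline\Omega)$ for every $\psi$ and all $F,H$ satisfying \eqref{F}, \eqref{H} \emph{if and only if}
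\begin{equation}\label{W}
\int_0^1\frac{\Cp\bigl(\overline B_r(\xi_0)\setminus\Omega\bigr)}{r^{\beta-2}}\,\frac{dr}r=\infty
\end{equation}
at every $\xi_0\in\partial\Omega$. Here $B_r(\xi_0)$ is the Heisenberg ball and, for compact $E$,
\begin{equation}\label{cap}
\Cp(E)=\inf\Bigl\{\limsup_{\rho\to\infty}\rho^{\beta-2}v\ :\ v\ge0\text{ and }\PP^+(D_H^2v)\ge0\text{ in }\Hn,\ v\ge1\text{ on }E\Bigr\}.
\end{equation}
We deduce it from a pointwise necessary and sufficient criterion for each single operator satisfying \eqref{L}, with no convexity or homogeneity assumption (Theorem \ref{wiener}). When $F$ is positively homogeneous, the regular points do not depend on $H$ at all.

The second group of results, in Section \ref{geo}, makes \eqref{W} explicit. Positive exterior density suffices for every $\Lambda/\lambda$. At a characteristic point of a $C^1$ domain, \eqref{W} is equivalent to a test on the horizontal slices of the complement, which are subsets of $\R^{2n}$. It follows (Theorem \ref{sharp}) that all domains of class $C^{1,\omega}$ satisfy \eqref{W} \emph{if and only if}
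\begin{equation}\label{omega}
\int_0^1\Bigl(\frac s{\omega(s)}\Bigr)^{\gamma/2}\frac{ds}s=\infty,\qquad \gamma=\frac\Lambda\lambda(2n-1)-1.
\end{equation}
Thus $C^{1,1}$ is always enough, whereas $C^{1,\alpha}$ with $\alpha<1$ is enough only if $n=1$ and $\lambda=\Lambda$.

The proofs need an interior Harnack inequality for an arbitrary ellipticity ratio. Those of \cite{GT,AT} restrict the ratio, so Section \ref{int} contains a full proof of the version that we use. It rests on an entropy estimate along an auxiliary heat flow. This method is used for kinetic equations in \cite{LMM}; see also \cite{DGPR}. We combine it with the complex commutation rule for the Heisenberg heat semigroup, for which see \cite{BBBC}.

\section{Preliminary facts}

The fields $X_i$ are left-invariant for the law $(z,t)\circ(z',t')=(z+z',t+t'+2x'\cdot y-2x\cdot y')$ and homogeneous for the dilations $\delta_r(z,t)=(rz,r^2t)$. They satisfy $[X_i,X_{n+i}]=-4\partial_t$. The balls $B_r(\xi_0)$ of the distance $\rho(\xi_0^{-1}\circ\xi)$ are convex subsets of $\R^{2n+1}$, of measure $|B_1|r^Q$. We omit the centre when it is clear. If $\sigma$ is the matrix whose rows are the $X_i$, then $\nabla_Hu=\sigma\nabla u$, $D_H^2u=\sigma D^2u\,\sigma^T$ and $\sigma\sigma^T\ge I$. A point of a $C^1$ boundary is \emph{characteristic} if all the $X_i$ are tangent there.

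Differential inequalities are meant in the viscosity sense \cite{CIL}. Subsolutions ($G[u]\le0$) are real valued and upper semicontinuous, and supersolutions ($G[u]\ge0$) are real valued and lower semicontinuous. Unless otherwise stated, constants depend only on $n,\lambda,\Lambda$. A radius $r$ is called \emph{small} if $Kr\le\eps_0$, for a sufficiently small constant $\eps_0>0$. In particular, all radii are small if $K=0$.

Set $\EE^\pm[u]=\PP^\pm(D_H^2u)\pm K|\nabla_Hu|$, so that $\EE^-[u]-M\le G[u]\le\EE^+[u]+M$. Given $\xi_0=(z_0,t_0)$, we use the functions
\[
\varphi(\xi)=e^{k|\xi-\xi_0|^2}-1,\qquad q_r(\xi)=\lambda^{-1}\bigl(4r^2-|z-z_0|^2\bigr).
\]
With $p=\nabla_H|\xi-\xi_0|^2$ we have $\EE^+[\varphi]\le(1+\varphi)(Kk|p|-\lambda k^2|p|^2-4n\lambda k)$. Hence, for a fixed large $k$ and for small $r$,
\begin{equation}\label{aux}
\EE^+[\varphi]\le-1\ \text{ in }\Hn,\qquad \EE^-[q_r]\ge1\ \text{ and }\ 0\le q_r\le4r^2/\lambda\ \text{ in }B_{2r}(\xi_0).
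\end{equation}
If $\EE^-[w]\le0$, then $w+\eps\varphi$ has no interior maximum. So $w$ obeys the maximum principle in bounded open sets. In particular, a subsolution of $G=0$ in $\Omega$ which is at most $\psi$ on $\partial\Omega$ is bounded above by $\max\psi+M\max_{\overline\Omega}\varphi$. The symmetric bound holds for supersolutions.

We need the Comparison Principle in the following form. The proof is the doubling argument of Ishii and Lions \cite{IL}.

\begin{lem}\label{diff}
Assume \eqref{L}. If $G[u]\le0\le G[v]$ in an open set, then $\EE^-[u-v]\le0$ there. Consequently $u-v$ obeys the maximum principle.
\end{lem}

\begin{proof}
Let $\zeta$ be smooth and let $u-v-\zeta$ have a strict local maximum at $\hat\xi$. The function $u(\xi)-\zeta(\xi)-v(\eta)-\frac j2|\xi-\eta|^2$ has local maxima $(\xi_j,\eta_j)\to(\hat\xi,\hat\xi)$, and $d=|\xi_j-\eta_j|$ satisfies $jd^2\to0$. Put $p=j(\xi_j-\eta_j)$. We apply \cite[Theorem 3.2]{CIL} and conjugate the resulting matrices by $\sigma(\xi_j)$ and $\sigma(\eta_j)$. This gives $S_1,S_2\in\mathcal S_{2n}$ such that
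\begin{gather}
F(\xi_j,S_1+D_H^2\zeta)+H(\xi_j,\sigma(\xi_j)p+\nabla_H\zeta)\le0\le F(\eta_j,S_2)+H(\eta_j,\sigma(\eta_j)p),\label{sums}\\
S_1a\cdot a-S_2b\cdot b\le C_0j\bigl(|a-b|^2+d^2|b|^2\bigr)\qquad(a,b\in\R^{2n}),\notag
\end{gather}
with $C_0$ independent of $j$. Taking $a=b$ gives $Z:=S_2-S_1+C_0jd^2I\ge0$. Taking $|b|=1$ and $a=(1+s)b$ gives $(2s+s^2)S_1b\cdot b\le\tr Z+C_0js^2$. The choice $s=\pm Ld/\lambda$ shows that $Ld|S_1|\le\lambda\tr Z+o(1)$, in the operator norm. Therefore
\[
F(\eta_j,S_2)\le F(\eta_j,S_1)-\lambda\tr Z+o(1)\le F(\xi_j,S_1)+o(1).
\]
Since $d|p|\to0$, the two values of $H$ in \eqref{sums} differ by at most $K|\nabla_H\zeta(\xi_j)|+o(1)$. Now \eqref{sums} and \eqref{F} give $\EE^-[\zeta](\hat\xi)\le0$.
\end{proof}

The next lemma changes the sign of the gradient term at a cost of order $r^2$. It is the reason why $H$ need not degenerate anywhere. We call $F$ \emph{homogeneous} if $F(\xi,sS)=sF(\xi,S)$ for $s>0$.

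\begin{lem}\label{hat}
Let $F$ be homogeneous and $r$ small. Suppose that $0\le v\le1$ and $F(\xi,D_H^2v)+K|\nabla_Hv|\ge0$ in $B_{2r}$. Then $\hat v=\frac13(4v-v^2)+3K^2\lambda^{-1}q_r$ satisfies
\[
F(\xi,D_H^2\hat v)-K|\nabla_H\hat v|\ge0,\qquad v\le\hat v\le\tfrac43v+CK^2r^2\qquad\text{in }B_{2r}.
\]
\end{lem}

\begin{proof}
The function $\Phi(s)=(4s-s^2)/3$ has $\frac23\le\Phi'\le\frac43$ on $[0,1]$ and $\Phi''=-\frac23$. Computing on test functions,
\[
F(\xi,D_H^2\Phi(v))-K|\nabla_H\Phi(v)|\ge-\tfrac83K|\nabla_Hv|+\tfrac23\lambda|\nabla_Hv|^2\ge-3K^2/\lambda .
\]
The claim follows from \eqref{aux}.
\end{proof}

\section{Interior estimates for Pucci--Heisenberg operators}\label{int}

\subsection{An entropy bound for the adjoint equation}

We work on the compact manifold $\NN=\Gamma\backslash\Hn$, where $\Gamma=(10\mathbb Z)^{2n}\times100\mathbb Z$. The ball $B_2(0)$ embeds in $\NN$, and the $X_i$ descend to divergence free fields. Let $P_s=e^{s\Delta_H}$, where $\Delta_H=\sum X_i^2$. The following facts are standard, and are obtained by periodizing the heat kernel of $\Hn$ \cite{Fo}. The semigroup $P_s$ is symmetric and Markov, and it commutes with translations in $t$. If $g$ is smooth, then $P_sg$ is smooth on $[0,\infty)\times\NN$. Finally, $\|P_sg\|_\infty\le Cs^{-Q/2}\|g\|_1$ for $0<s\le1$.

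\begin{lem}\label{entropy}
Let $\mu\ge1$ be a smooth function and $Y$ a smooth symmetric matrix field on $\NN$, with $\lambda\mu I\le Y\le\Lambda\mu I$. Set $\nu=\sum X_iX_jY_{ij}$. If $\int\mu+\int|\nu|\le C_0$, then $\int\mu\log\mu\le C(n,\lambda,\Lambda,C_0)$.
\end{lem}

\begin{proof}
Let $N\ge48$ be a number to be chosen. In the first two steps, constants may depend on $C_0$ but not on $N$. Put
\[
b_k=N2^{-k},\qquad\kappa(h)=\tfrac2\pi(1+h^2)^{-2},\qquad V_kg(z,t)=\int_\R g(z,t-b_kh)\kappa(h)\,dh .
\]
For $k\ge1$ and $2^{-k}\le s<2^{1-k}$ define $\Pi_s=P_sV_kV_{k+1}\cdots$. The infinite product averages in $t$ against the law of $\sum_{j\ge k}b_jh_j$, where the $h_j$ are independent with density $\kappa$. The $V_k$ commute with $P_s$ and with the $X_i$, and $\Pi_s=V_kP_{s/2}\Pi_{s/2}$. For $0<s<1$ set
\[
\mu_s=\Pi_s\mu,\quad Y_s=\Pi_sY,\quad A_s=\frac{Y_s}{\mu_s},\quad
\mathcal I(s)=\int\frac{|\nabla_H\mu_s|^2}{\mu_s},\quad \mathcal D(s)=\int\mu_s|\nabla_HA_s|^2,
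\]
with Hilbert--Schmidt norms. Then $\lambda I\le A_s\le\Lambda I$ and $1\le\mu_s\le Cs^{-Q/2}$. Since $\mu$ is smooth, $\mathcal I$ is bounded on $(0,1)$.

\medskip\noindent\emph{First step: $\int_0^1\mathcal D\le C$.}
On each dyadic interval $\mu_s$ and $Y_s$ solve the heat equation, so
\[
(\partial_s-\Delta_H)\frac{|Y_s|^2}{\mu_s}=-2\mu_s|\nabla_HA_s|^2 .
\]
At the points $s=2^{-k}$ the quantity $\int|Y_s|^2/\mu_s$ can only jump down, by Jensen's inequality. It lies between $0$ and $2n\Lambda^2C_0$, and the claim follows.

\medskip\noindent\emph{Second step: $\int_0^1\mathcal I\le C$.}
Let $Z_a$ run over the $2n$ complex fields $X_j+i\epsilon_aX_{n+j}$, where $\epsilon_a=\pm1$. Then $[Z_a,\Delta_H]=8i\epsilon_a\partial_tZ_a$. So on the Fourier mode where $\partial_t=i\tau$ we have
\begin{equation}\label{comm}
Z_aP_s=e^{-8\epsilon_as\tau}P_sZ_a .
\end{equation}
For real $c$ with $|c|\le b_k/2$, define $V_{k,c}$ like $V_k$, but with kernel $\kappa(h-ic/b_k)$. Shifting the contour gives $V_{k,c}=e^{c\tau}V_k$ on the same mode. Moreover $|\kappa(h-iy)-\kappa(h)|\le C|y|\kappa(h)$ for $|y|\le\frac12$, so
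\begin{equation}\label{shift}
|V_{k,c}g-V_kg|\le C\,|c|\,b_k^{-1}\,V_k|g| .
\end{equation}
Write $\nu=\sum Z_aZ_bY^{ab}$, where the $Y^{ab}$ are constant linear combinations of the $Y_{ij}$. Let $2^{-k}\le s<2^{1-k}$. Comparing Fourier coefficients by means of \eqref{comm}, we obtain
\[
\Pi_sZ_aZ_bY^{ab}-Z_aZ_bY_s^{ab}=Z_a\bigl(V_{k,c}-V_{k,c'}\bigr)P_{s/2}Z_bY^{ab}_{s/2},
\]
where $c=(8\epsilon_a+4\epsilon_b)s$ and $c'=-4\epsilon_bs$. Both numbers are at most $24b_k/N$ in absolute value. We sum over $a,b$, take real parts and use \eqref{shift}. The result is
\begin{equation}\label{smoothed}
\Pi_s\nu=\sum X_iX_j(Y_s)_{ij}+\sum X_iE_i,\qquad |E|\le\frac CN\,V_kP_{s/2}|\nabla_HY_{s/2}| .
\end{equation}
Since $\mu_s=V_kP_{s/2}\mu_{s/2}$, the Cauchy--Schwarz inequality gives
\[
\int\frac{|E|^2}{\mu_s}\le\frac C{N^2}\int\frac{|\nabla_HY_{s/2}|^2}{\mu_{s/2}}\le\frac C{N^2}\bigl(\mathcal I(s/2)+\mathcal D(s/2)\bigr).
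\]
Multiply \eqref{smoothed} by $\log\mu_s$ and integrate by parts, using $Y_s=\mu_sA_s$. This yields
\[
\lambda\mathcal I(s)\le\|\nu\|_1\|\log\mu_s\|_\infty+C\,\mathcal I(s)^{1/2}\Bigl(\mathcal D(s)+\int\frac{|E|^2}{\mu_s}\Bigr)^{1/2}.
\]
Hence
\[
\mathcal I(s)\le C(1+|\log s|)+C\mathcal D(s)+CN^{-2}\bigl(\mathcal I(s/2)+\mathcal D(s/2)\bigr).
\]
We integrate over $(0,1)$ and fix $N$ so large that the term $\mathcal I(s/2)$ is absorbed.

\medskip\noindent\emph{Third step: the entropy.}
The function $s\mapsto\int\mu_s\log\mu_s$ is at most $C$ near $s=1$ and tends to $\int\mu\log\mu$ as $s\to0$. On each dyadic interval its derivative is $-\mathcal I(s)$. It remains to sum its downward jumps $J_k$ at the points $2^{-k}$.

Write $g^h(z,t)=g(z,t-b_kh)$ and $\mathcal H(f|g)=\int f\log(f/g)$. Let $2^{-k-1}\le s<2^{-k}$. The left limit at $2^{-k}$ is $g=P_{2^{-k}-s}\mu_s$, and $\mu_{2^{-k}}=V_kg$. Therefore
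\[
J_k=\int\mathcal H(g^h|V_kg)\kappa(h)\,dh\le\int\mathcal H(g^h|g)\kappa(h)\,dh\le\int\mathcal H(\mu_s^h|\mu_s)\kappa(h)\,dh .
\]
The two sides of the first inequality differ by $\mathcal H(V_kg|g)\ge0$, and the second is Jensen's inequality.

The function $\mu_s$ is the image of a positive function under $V_{k+1}$, and $|\kappa'|\le2\kappa$. So $|\log(\mu_s^h/\mu_s)|\le4|h|$. A vertical translation by $y$ is a composition of four flows of $\pm X_1,\pm X_{n+1}$, each for time $|y|^{1/2}/2$, and these flows preserve the measure. So $\|\sqrt{\mu_s^h}-\sqrt{\mu_s}\|_2^2\le Cb_k|h|\,\mathcal I(s)$. The inequality $x\log x-x+1\le C(1+|\log x|)(\sqrt x-1)^2$ now gives
\[
\mathcal H(\mu_s^h|\mu_s)\le Cb_k(|h|+h^2)\,\mathcal I(s).
\]
As $\kappa$ has a finite second moment, $J_k\le CN2^{-k}\mathcal I(s)$. We average in $s$ and sum in $k$ to get $\sum J_k\le CN\int_0^1\mathcal I$.
\end{proof}

\begin{lem}\label{abp}
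There is a uniformly integrable family $\mathcal A$ of probability densities on $\NN$, depending only on $n,\lambda,\Lambda$, such that
\[
\max w\le\sup_{\mu\in\mathcal A}\int\bigl(w+\PP^-(D_H^2w)\bigr)^+\mu\qquad\text{for all }w\in C^\infty(\NN).
\]
\end{lem}

\begin{proof}
Given $\eps>0$, a partition of unity provides a smooth field $\lambda I\le A\le\Lambda I$ with $-\tr(AD_H^2w)\le\PP^-(D_H^2w)+\eps$. The operator $\mathcal Lg=g-\tr(AD_H^2g)$ satisfies $\max g\le\max\mathcal Lg$ for smooth $g$. So, if $g_0$ is a smooth probability density, the functional $\mathcal Lg\mapsto\int gg_0$ is well defined and dominated by the maximum. By the Hahn--Banach theorem it is represented by a probability measure $\mu$. This means that
\[
\mu-\sum X_iX_j(A_{ij}\mu)=g_0 ,
\]
so $\mu$ is smooth by H\"ormander's theorem \cite{Ho}. Lemma \ref{entropy}, applied to $\mu+1$ and $Y=\mu A+\lambda I$, gives $\int\mu\log(1+\mu)\le C$. Let $\mathcal A$ be the set of probability densities satisfying this bound. We have $\int wg_0=\int(\mathcal Lw)\mu$, and $g_0$ and $\eps$ are arbitrary.
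\end{proof}

\subsection{A Harnack inequality for ordered pairs}

We follow the Krylov--Safonov scheme through a critical density and a double ball property; see \cite{CC,DGL}.

\begin{lem}\label{density}
There is $\delta\in(0,1)$ with the following property. Let $r$ be small, and let $U\ge0$ satisfy $\EE^+[U]\ge0$ in $B_{2r}$. If $|\{U\le1\}\cap B_{2r}|\le\delta|B_{2r}|$, then $U\ge\frac12$ in $B_r$.
\end{lem}

\begin{proof}
We may assume that the centre is $0$, that $r=1$ and that $K\le1$. The function $w_0=(1-U-\rho^4/4)^+$ is supported in $\overline B_{\sqrt2}$. Extended by zero, it satisfies $\PP^-(D_H^2w_0)-|\nabla_Hw_0|\le C$. Since $\PP^-(S+p\otimes p)\le\PP^-(S)-\lambda|p|^2$, the function $w=e^{w_0}-1$ satisfies $0\le w\le2$ and $\PP^-(D_H^2w)\le C_1$. Set
\[
w^\eps(\xi)=\sup_{\eta\in\Hn}\bigl(w(\eta\circ\xi)-|\eta|^2/\eps-\tfrac18\bigr)^+ .
\]
For $\eps$ close to $0$ this function has compact support in $B_2$. It is semiconvex, as one sees by taking $\eta\circ\xi$ as the variable. By left-invariance, $\PP^-(D_H^2w^\eps)\le C_1$. As $\eps\downarrow0$, the sets $E_\eps=\{w^\eps>0\}$ decrease to a subset of $\{w\ge\frac18\}\subset\{U\le1\}$. Fix $\eps$ with $|E_\eps|\le2\delta|B_2|$.

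Let $w_j$ be Euclidean mollifications of $w^\eps$. Their Hessians are uniformly bounded below, and converge a.e.\ to the pointwise Hessian of $w^\eps$. The latter vanishes a.e.\ outside $E_\eps$. Hence the functions $(w_j+\PP^-(D_H^2w_j))^+$ are uniformly bounded, and converge a.e.\ to a function not larger than $(2+C_1)\chi_{E_\eps}$. Lemma \ref{abp} and uniform integrability give
\[
\max w-\tfrac18\le(2+C_1)\sup_{\mu\in\mathcal A}\int_{E_\eps}\mu\le\tfrac18
\]
for a suitable $\delta$. So $w_0\le\frac14$, which proves the claim.
\end{proof}

\begin{lem}\label{double}
Let $r$ be small, $U\ge0$ and $\EE^+[U]\ge0$ in $B_{4r}$. Then $\inf_{B_r}U\le C_2\inf_{B_{2r}}U$, with $C_2>1$.

If the hypotheses hold only in $B_{2r}$, then for $0<\theta\le\frac1{16}$
\begin{equation}\label{chain}
\inf_{B_{\theta r}(\xi)}U\le C_\theta\inf_{B_r}U\qquad\text{for all }\xi\in\overline B_{7r/4}.
\end{equation}
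\end{lem}

\begin{proof}
We may assume that the centre is $0$, that $r=1$ and that $\inf_{B_1}U=1$. Apply Lemma \ref{hat} in $B_4$, with $F=\PP^+$ and $v=\min(U,1)$. By \eqref{fund} and comparison, $\hat v\ge2^{2-\beta}(\rho^{2-\beta}-3^{2-\beta})$ in $B_3\setminus B_{1/2}$. So $\hat v\ge c$ in $B_2$, and $U\ge c/2$ there for a suitable $\eps_0$.

For the second claim, let $\xi,\xi'\in\overline B_{7r/4}$ be at distance at most $\theta r$. The first claim gives $\inf_{B_{\theta r}(\xi)}U\le C_2\inf_{B_{\theta r}(\xi')}U$. Any two points of $\overline B_{7r/4}$ are joined by a number of such steps depending only on $n$ and $\theta$.
\end{proof}

\begin{lem}\label{weak}
There is $\alpha_0>0$ such that, if $K\le\eps_0$, $U\ge0$ and $\EE^+[U]\ge0$ in $B_{16}$, then
\[
|\{U>a\}\cap B_1|\le C\bigl(a^{-1}\textstyle\inf_{B_1}U\bigr)^{\alpha_0}\qquad\text{for all }a>0.
\]
\end{lem}

\begin{proof}
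It suffices to prove the bound $Ca^{-\alpha_0}$ when $\inf_{B_1}U\le1$. Put $C_3=4C_2$. Suppose that $\xi\in B_2$, $s\le1$ and
\begin{equation}\label{stop}
|\{U>C_3a\}\cap B_s(\xi)|\ge(1-\delta)|B_s| .
\end{equation}
Lemmas \ref{density} and \ref{double} give $U>a$ in $B_s(\xi)$. Doubling the radius until it lies in $[3,6)$, we find $a\le Cs^{-\log_2C_2}$. That is, $s\le Ca^{-c}$.

With these constants, put $a_k=a_0C_3^k$, $R_0=2$ and $R_{k+1}=R_k-Ca_k^{-c}$. Choose $a_0$ so large that $R_k>1$ for all $k$. Let $E_k=\{U>a_k\}\cap B_{R_k}$, which is open. For $\xi\in E_{k+1}$ and $a=a_k$, inequality \eqref{stop} holds for $s$ near $0$ and fails for $s=1$. So it is an equality for some $s$. The corresponding ball lies in $E_k$, and a fraction $\delta$ of it lies outside $\{U>a_{k+1}\}$. Vitali's covering lemma gives $|E_k\setminus E_{k+1}|\ge5^{-Q}\delta|E_{k+1}|$. Hence $|E_k|$ decays geometrically.
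\end{proof}

\begin{thm}\label{harnack}
Let $r$ be small. Suppose that $U\ge0$, $W\le U$ and $\EE^-[W]\le0\le\EE^+[U]$ in $B_{2r}$. Then, with a constant $C_H>1$,
\[
\sup_{B_{7r/4}}W\le C_H\inf_{B_r}U .
\]
\end{thm}

\begin{proof}
Assume first that the hypotheses hold in $B_{16}(0)$, with $K\le\eps_0$ and $\inf_{B_1}U\le1$. Let $\xi_1$ maximize $(1-\rho)^{Q/\alpha_0}W^+$ on $\overline B_1$. We may suppose that $d=1-\rho(\xi_1)$ and $w=W(\xi_1)$ are positive. Define $\theta$ by $(1-\theta)^{-Q/\alpha_0}=\frac54$. Then $\frac54-W/w$ is a nonnegative supersolution of $\EE^+=0$ in $B_{\theta d}(\xi_1)$, and equals $\frac14$ at the centre. By Lemmas \ref{density} and \ref{weak},
\[
\delta|B_{\theta d}|\le|\{W\ge w/4\}\cap B_1|\le|\{U>w/5\}\cap B_1|\le Cw^{-\alpha_0}.
\]
Hence $W(0)\le d^{Q/\alpha_0}w\le C$.

In the general case, scaling gives $W(\xi)\le C\inf_{B_{r/64}(\xi)}U$ for $\xi\in B_{7r/4}$. We conclude by \eqref{chain}.
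\end{proof}

\begin{cor}\label{decay}
Let $r$ be small. Suppose that $W\le U$ are bounded and $\EE^-[W]\le0\le\EE^+[U]$ in $B_{2r}$. Then $\mathcal O(s)=\sup_{B_s}W-\inf_{B_s}U$ satisfies $\mathcal O(r)\le(1-C_H^{-1})\mathcal O(2r)$.

In particular, every bounded solution of $G[u]=0$ in $B_{2r}$ satisfies
\begin{equation}\label{holder}
\osc_{B_r}u\le(1-C_H^{-1})\osc_{B_{2r}}u+CMr^2 .
\end{equation}
\end{cor}

\begin{proof}
Subtracting a constant from both functions, assume $\inf_{B_{2r}}U=0$. Theorem \ref{harnack} gives $\mathcal O(r)\le(1-C_H^{-1})\sup_{B_r}W$, which proves the first claim. For the second, take $U=u+Mq_r$ and $W=u-Mq_r$.
\end{proof}

\section{Solvability of Dirichlet problems with continuity up to the boundary}

In this section $\xi_0\in\partial\Omega$. The balls $B_r$ and the functions $\varphi$, $q_r$ are centred at $\xi_0$.

\subsection{First case: a fixed operator satisfying the Comparison Principle}

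We assume \eqref{L} throughout this subsection. A \emph{lower function} for $\psi$ is a function which is upper semicontinuous on $\overline\Omega$, is a subsolution in $\Omega$, and is at most $\psi$ on $\partial\Omega$. \emph{Upper functions} are defined symmetrically. Let $\underline u_\psi$ be the supremum of the lower functions and $\overline u_\psi$ the infimum of the upper ones. By Lemma \ref{diff}, $\underline u_\psi\le\overline u_\psi$. Both coincide with the solution of \eqref{D} in $C(\overline\Omega)$ if there is one.

\begin{defi}
The point $\xi_0$ is \emph{regular} for $G$ if, for every $\psi\in C(\partial\Omega)$, both $\underline u_\psi(\xi)$ and $\overline u_\psi(\xi)$ tend to $\psi(\xi_0)$ as $\xi\to\xi_0$ in $\Omega$.
\end{defi}

Let $G_0[u]=G[u]-H(\xi,0)$. Constants solve $G_0=0$, and $\EE^-\le G_0\le\EE^+$.

\begin{defi}\label{ca}
For $a>0$, the \emph{local capacity} at height $a$ is
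\[
c_a(r)=\inf\Bigl\{\inf_{B_r}v\ :\ v\ge0\text{ and }G_0[v]\ge0\text{ in }B_{2r},\ \ v\ge a\text{ on }\overline B_r\setminus\Omega\Bigr\}\in[0,a].
\]
We call such functions $v$ \emph{admissible}. We define $c_{-a}(r)$ in the same way from the dual operator $u\mapsto-G[-u]$, which satisfies the same hypotheses as $G$. When $F=\PP^+$, $H=0$ and $a=1$, we write simply $c(r)$.
\end{defi}

The criterion for $G$ will be
\begin{equation}\label{WG}
\sum_{k\ge1}c_a(2^{-k})=\infty\qquad\text{for every }a\ne0 .
\end{equation}
If $v$ is admissible for $c_a(r)$, then Lemma \ref{hat} with $F=\PP^+$ applies to $\min(v/|a|,1)$. So for small $r$
\begin{equation}\label{lower}
c_a(r)\ge|a|\bigl(\tfrac34c(r)-CK^2r^2\bigr).
\end{equation}

\begin{lem}\label{growth}
Let $u$ be an upper function for $\psi$ and let $R$ be small. Put $b=\min_{\partial\Omega\cap\overline B_R}\psi$ and $h(r)=\sup_{\Omega\cap B_r}(b-u)^+$. If $2r\le R$ and $0<a\le h(2r)$, then
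\[
h(r)\le h(2r)-c_a(r)+4Mr^2/\lambda .
\]
\end{lem}

\begin{proof}
Let $\tilde u=\min(u,b)$ in $\Omega\cap B_R$ and $\tilde u=b$ in $B_R\setminus\Omega$. This function is lower semicontinuous. A test function touching it from below at a point where $\tilde u=b$ has a local maximum there. At any other point, the test function touches $u$. Hence $G_0[\tilde u]\ge-M$. By \eqref{aux}, the function $\tilde u-b+h(2r)+Mq_r$ is admissible for $c_a(r)$, and the claim follows.
\end{proof}

\begin{lem}\label{suff}
If \eqref{WG} holds, then $\xi_0$ is regular. If all boundary points are regular, then \eqref{D} has a unique solution in $C(\overline\Omega)$ for every $\psi$.
\end{lem}

\begin{proof}
In Lemma \ref{growth}, $h(R)$ is bounded independently of $u$. We sum the inequality of that lemma over dyadic radii. By \eqref{WG}, for each $a>0$ there is then a radius $r$, independent of $u$, with $h(r)<a$. Hence
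\begin{equation}\label{half}
\liminf_{\xi\to\xi_0}\overline u_\psi(\xi)\ge\psi(\xi_0)\qquad\text{for every }\psi .
\end{equation}

Now fix $\psi$ and $\eps>0$. Let $\psi_0=\psi(\xi_0)-\eps-A\varphi$, with $A\ge M$ so large that $\psi_0\le\psi$ on $\partial\Omega$. By \eqref{aux}, $G[\psi_0]\ge0$. Let $w$ be the infimum of the \emph{continuous} upper functions for $\psi_0$. It is bounded and upper semicontinuous, and $\overline u_{\psi_0}\le w\le\psi_0$.

We claim that $w$ is a subsolution. Otherwise a smooth $\zeta$ touches $w$ strictly from above at the centre of a closed ball $B\subset\Omega$ on which $G[\zeta]>0$. For some $\eps'>0$ we have $w<\zeta-\eps'$ on $\partial B$. By compactness, the minimum $u$ of finitely many continuous upper functions satisfies the same inequality. Replacing $u$ by $\min(u,\zeta-\eps')$ in $B$ contradicts the definition of $w$.

Thus $w$ is a lower function for $\psi$. By \eqref{half} for $\psi_0$, we get $\liminf_{\xi\to\xi_0}\underline u_\psi\ge\psi(\xi_0)-\eps$. The same argument for the dual operator gives $\limsup_{\xi\to\xi_0}\overline u_\psi\le\psi(\xi_0)+\eps$. So $\xi_0$ is regular.

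Finally, suppose that all boundary points are regular. Let $u=\underline u_\psi$ in $\Omega$ and $u=\psi$ on $\partial\Omega$. The upper semicontinuous envelope of $u$ is a lower function, so it equals $u$. The lower envelope $u_*$ is an upper function, by the Perron--Ishii argument \cite[Section 4]{CIL}. Lemma \ref{diff} gives $u=u_*$ and uniqueness.
\end{proof}

\begin{lem}\label{ball}
Suppose that $\xi_0$ lies on a closed Euclidean ball disjoint from $\Omega$, or that $\Omega$ is of class $C^1$ and $\xi_0$ is not characteristic. Then $\liminf_{r\to0}c(r)>0$, and $\xi_0$ is regular.
\end{lem}

\begin{proof}
Left translations are affine, so we may assume $\xi_0=0$. In the first case the complement of $\Omega$ contains a set $\{\nu\cdot\xi\ge C_0|\xi|^2\}$, with $\nu=(\nu',\nu_t)\ne0$. The point $\delta_r(z,t)$ belongs to this set when
\[
\nu'\cdot z+r\nu_tt\ge C_0r(|z|^2+r^2t^2).
\]
For $r$ close to $0$ this holds on any given compact subset of $\{\nu'\cdot z>0\}$ if $\nu'\ne0$, and of $\{\nu_tt>C_0|z|^2\}$ if $\nu'=0$. In the second case $\nu'\neq0$, and the same argument works with $o(|\xi|)$ in place of $C_0|\xi|^2$.

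So $B_r\setminus\Omega$ contains a ball of radius $\theta r$, with $\theta$ independent of $r$. By \eqref{chain}, $c(r)\ge1/C_\theta$. Regularity follows from \eqref{lower} and Lemma \ref{suff}.
\end{proof}

\begin{lem}\label{pot}
Let $a>0$, and let $O\subset B_{2r}$ be an open set containing $\overline B_r\setminus\Omega$. There are a compact set $E$ with $\overline B_r\setminus\Omega\subset E\subset O\cap B_{9r/8}$ and a function $u\in C(\overline B_{2r})$ such that
\[
0\le u\le a,\qquad u=a\text{ on }E,\qquad G_0[u]\ge0\text{ in }B_{2r},\qquad G_0[u]=0\text{ in }B_{2r}\setminus E.
\]
Moreover, $u\le v$ for every admissible $v$ such that $v>a$ on $O$.
\end{lem}

\begin{proof}
Take for $E$ a finite union of closed Euclidean balls. Since $B_{2r}$ is convex, Lemma \ref{ball} applies at every boundary point of $B_{2r}\setminus E$. We solve $G_0[u]=0$ there, with data $a$ on $\partial E$ and $0$ on $\partial B_{2r}$, and we set $u=a$ on $E$. The inequalities $0\le u\le a$ and $u\le v$ follow by comparison. At points of $E$ the function $u$ attains its maximum, so it is a supersolution there too.
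\end{proof}

For the converse we bound a potential at $\xi_0$ by the tail of the Wiener series, as Kilpel\"ainen and Mal\'y \cite{KM} do for quasilinear equations. Here there is no Riesz measure, and Corollary \ref{decay} takes its place.

\begin{thm}\label{wiener}
Let $\Omega$ be a bounded open set, and let $F$ and $H$ satisfy \eqref{F}--\eqref{L}.
\begin{itemize}
\item[(i)] A point $\xi_0\in\partial\Omega$ is regular if and only if \eqref{WG} holds.
\item[(ii)] Problem \eqref{D} has a solution in $C(\overline\Omega)$ for every $\psi$ if and only if \eqref{WG} holds at every boundary point. The solution is unique.
\item[(iii)] If $F$ is homogeneous, it suffices to check \eqref{WG} for $a=\pm1$, and $F+H$ has the same regular points as $F$.
\end{itemize}
\end{thm}

\begin{proof}
By Lemma \ref{suff}, for (i) and (ii) we only have to show that $\xi_0$ is irregular when one of the series in \eqref{WG} converges. By duality we may assume $a>0$.

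\medskip\noindent\emph{First step: a potential.}
Fix $\ell\ge4$ such that $C_H(1-C_H^{-1})^{\ell-1}\le\frac12$. Let $r_0$ be a small dyadic radius, to be chosen, and put $r_j=2^{-\ell j}r_0$. For each $j\ge0$ choose $v_j$ admissible for $c_a(r_j)$, such that
\[
v_j>a\ \text{ on }\overline B_{r_j}\setminus\Omega,\qquad d_j:=\inf_{B_{r_j}}v_j\le c_a(r_j)+r_j .
\]
Fix $J\ge1$. The set
\[
O=\{v_0>a\}\setminus\bigcup_{j=0}^J\{\xi\in\overline B_{r_j}:v_j(\xi)\le a\}
\]
is open and contains $\overline B_{r_0}\setminus\Omega$. Let $E$ and $u$ be given by Lemma \ref{pot} with $r=r_0$. The numbers $m_j=\inf_{B_{r_j}}u$ are nondecreasing. Since $u\le v_0$, inequality \eqref{chain} gives $m_1\le Cd_0$.

\medskip\noindent\emph{Second step: a recursion.}
For $0\le j\le J$ consider, in $B_{r_j}$,
\[
U=u-m_j,\qquad W=(U-v_j)^+ .
\]
Then $0\le W\le U\le W+v_j$ and $\EE^+[U]\ge0$. Outside $E$ we have $\EE^-[W]\le0$, by Lemma \ref{diff}. Near each point of $E\cap B_{r_j}$ we have $v_j>a\ge u$, so $W=0$. Thus $\EE^-[W]\le0$ in the whole ball $B_{r_j}$.

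Let $\mathcal O$ be as in Corollary \ref{decay}. Theorem \ref{harnack} gives $\mathcal O(r_j/2)\le C_H(m_{j+1}-m_j)$. Applying the corollary $\ell-1$ times, we get $\mathcal O(r_{j+1})\le\frac12(m_{j+1}-m_j)$. Hence, in $B_{r_{j+1}}$,
\[
u-m_{j+1}=U-\inf_{B_{r_{j+1}}}U\le\mathcal O(r_{j+1})+v_j\le\tfrac12(m_{j+1}-m_j)+v_j .
\]
Taking the infimum over $B_{r_{j+2}}$ and using \eqref{chain} for $v_j$, we obtain
\[
m_{j+2}-m_{j+1}\le\tfrac12(m_{j+1}-m_j)+Cd_j .
\]
Summing over $0\le j\le J$ yields
\[
m_{J+2}\le2m_1+C\sum_{j=0}^Jd_j\le C\sum_{j=0}^\infty\bigl(c_a(r_j)+r_j\bigr).
\]
Since the series converges, we can choose $r_0$, independently of $J$, so that $m_{J+2}<a/4$ and $4Mr_0^2/\lambda\le a/4$.

\medskip\noindent\emph{Third step: a datum which is not attained.}
Let $\psi=a-A\varphi$, with $A\ge M$ so large that $\psi<0$ outside $B_{r_0/2}$. This smooth function does not depend on $J$, and $G[\psi]\ge0$. Define
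\[
w=\min(\psi,\,u+Mq_{r_0})\ \text{ in }\overline\Omega\cap B_{r_0},\qquad w=\psi\ \text{ in }\overline\Omega\setminus B_{r_0/2}.
\]
The two definitions agree on the overlap, and $w$ is a continuous supersolution. It equals $\psi$ on $\partial\Omega$, because $u=a\ge\psi$ on $\partial\Omega\cap B_{r_0}$. Hence $\overline u_\psi\le w$.

There is a point of $B_{r_{J+2}}$ where $u<a/4$. It lies in $\Omega$, and $\overline u_\psi\le a/2$ there. Letting $J\to\infty$, we find
\[
\liminf_{\xi\to\xi_0}\overline u_\psi(\xi)\le a/2<\psi(\xi_0).
\]
This proves (i) and (ii).

\medskip\noindent\emph{Fourth step: homogeneous operators.}
Let $a>0$, and let $c^F_1$ be the local capacity of $F$ alone at height $1$. Supersolutions of $F$ or of $G_0$ are supersolutions of $F+K|\nabla_H\cdot|$. Supersolutions of $F-K|\nabla_H\cdot|$ are supersolutions of both $F$ and $G_0$. So, by Lemma \ref{hat}, each of the numbers $c_a(r)/a$ and $c^F_1(r)$ is at most $\frac43$ times the other, plus $CK^2r^2$. The same holds for the dual operators. The errors are summable over dyadic radii, and (iii) follows.
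\end{proof}

We do not know whether the independence of $H$ in (iii) persists when $F$ is not homogeneous.

\subsection{Second case: all continuous operators}

We now drop \eqref{L}. The capacity \eqref{cap} is monotone and left-invariant, and $\Cp(\delta_rE)=r^{\beta-2}\Cp(E)$. The supersolution $\min(1,\rho^{2-\beta})$ shows that $\Cp(\overline B_r)\le r^{\beta-2}$.

\begin{lem}\label{equiv}
For all $r>0$ we have $c(r)\le r^{2-\beta}\Cp(\overline B_r\setminus\Omega)\le Cc(r)$. Hence \eqref{W} is equivalent to $\sum c(2^{-k})=\infty$.
\end{lem}

\begin{proof}
We may assume $\xi_0=0$ and $r=1$. Let $v$ compete in \eqref{cap} and put $m=\inf_{B_1}v$. For $s<1<R$, comparison gives $v\ge ms^{\beta-2}(\rho^{2-\beta}-R^{2-\beta})$ in $B_R\setminus B_s$. Thus
\begin{equation}\label{had}
\inf_{B_1}v\le\limsup_{\rho\to\infty}\rho^{\beta-2}v ,
\end{equation}
which proves the first inequality.

Now let $v$ be admissible for $c(1)$. After adding an arbitrarily small constant, $v>1$ on $\overline B_1\setminus\Omega$ and $m=\inf_{B_1}v>0$. Let $u\le v$ be given by Lemma \ref{pot} for $\PP^+$, with $O=\{v>1\}$. If $\rho(\xi)=\frac54$, then $u$ is a solution in $B_{1/8}(\xi)$. So Theorem \ref{harnack} and \eqref{chain} give
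\begin{equation}\label{sphere}
u(\xi)\le C_H\inf_{B_{1/16}(\xi)}u\le C_4\inf_{B_1}u\le C_4m .
\end{equation}
Choose constants $C_5,C_6>0$ such that $C_6(7/4)^{2-\beta}<C_5$ and $C_4+C_5<C_6(5/4)^{2-\beta}$. Consider the function equal to $u+C_5m$ for $\rho\le\frac54$, to $C_6m\rho^{2-\beta}$ for $\rho\ge\frac74$, and to the minimum of the two in between. It is a supersolution in $\Hn$ and competes in \eqref{cap}. Hence $\Cp(\overline B_1\setminus\Omega)\le C_6m$.

The last claim follows from the monotonicity of $\Cp$.
\end{proof}

\begin{thm}\label{main}
Let $0<\lambda\le\Lambda$ and let $\Omega\subset\Hn$ be a bounded open set. The following are equivalent.
\begin{itemize}
\item[(a)] Condition \eqref{W} holds at every $\xi_0\in\partial\Omega$.
\item[(b)] For all continuous $F,H$ satisfying \eqref{F}, \eqref{H} and every $\psi\in C(\partial\Omega)$, problem \eqref{D} has a viscosity solution in $C(\overline\Omega)$.
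\item[(c)] For $F=\PP^+$, $H=0$ and every $\psi\in C(\partial\Omega)$, problem \eqref{D} has a viscosity solution in $C(\overline\Omega)$.
\end{itemize}
The solution in (b) is unique if \eqref{L} holds.

Moreover, for any bounded open $\Omega$, every solution $u\in C(\overline\Omega)$ of \eqref{D} satisfies, for $\xi_0\in\partial\Omega$ and small radii $r<R$,
\begin{equation}\label{mod}
\sup_{\Omega\cap B_r}|u-\psi(\xi_0)|\le\osc_{\partial\Omega\cap\overline B_R}\psi+C'R^2+C'\exp\Bigl(-c_*\int_r^R\frac{\Cp(\overline B_s\setminus\Omega)}{s^{\beta-2}}\frac{ds}s\Bigr).
\end{equation}
Here $c_*>0$ depends only on $n,\lambda,\Lambda$, while $C'$ depends also on $K$, $M$, $\Omega$ and $\max|\psi|$.
\end{thm}

\begin{proof}
We begin with \eqref{mod}. The solution $u$ is an upper function for the operator $\EE^++M$, which satisfies \eqref{L}. Apply Lemma \ref{growth} to this operator with $a=h(2s)$, and use \eqref{lower} and the bound $h\le C'$. We get
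\[
h(s)\le\bigl(1-\tfrac34c(s)\bigr)h(2s)+C's^2\qquad(2s\le R).
\]
By iteration,
\[
h(2^{-j}R)\le C'\exp\Bigl(-\tfrac34\sum_{i=1}^jc(2^{-i}R)\Bigr)+C'R^2 .
\]
Choose $j$ with $2^{-j-1}R<r\le2^{-j}R$. By Lemma \ref{equiv} and the bound $\Cp(\overline B_s)\le s^{\beta-2}$, the integral in \eqref{mod} is at most $\log2+C\sum_{i=1}^jc(2^{-i}R)$. This gives the lower bound for $u-\psi(\xi_0)$. The upper bound follows by considering $-u$.

Assume (a). Let $F_j$ be mollifications of $F$ in $\xi$. Let $H_j$ be mollifications in $(\xi,p)$, at scale $1/j$, of $H$ truncated at $\pm j$. They converge locally uniformly to $F$ and $H$. They satisfy \eqref{F}, and \eqref{H} with $M+K$ in place of $M$. They also satisfy \eqref{L}, with constants depending on $j$.

By Lemma \ref{equiv}, \eqref{lower} and Theorem \ref{wiener}, the corresponding problems have solutions $u_j\in C(\overline\Omega)$. These are uniformly bounded. They are equicontinuous at interior points by \eqref{holder} and at boundary points by \eqref{mod}, since neither estimate involves \eqref{L}. A subsequence therefore converges uniformly on $\overline\Omega$, and the limit solves \eqref{D} by stability. This proves (b).

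Clearly (b) implies (c), and (c) implies (a) by Theorem \ref{wiener} and Lemma \ref{equiv}. Uniqueness follows from Lemma \ref{diff}.
\end{proof}

\begin{exa}
Uniqueness requires some condition like \eqref{L}. Let $F(S)=-\tr S$ and $H(\xi,p)=4(Q+2)\min(|z|^2,|p|^{2/3})$. We have $\Delta_H\rho^4=4(Q+2)|z|^2$ and $|\nabla_H\rho^4|=4|z|\rho^2\ge|z|^3$. So both $0$ and $\rho^4-1$ solve \eqref{D} in $B_1(0)$ with $\psi=0$. In this ball $H$ satisfies the hypotheses of \cite{CT}, whose uniqueness statements must therefore also be read with an additional structure condition.
\end{exa}

\section{Geometric conditions and characteristic points}\label{geo}

We first show that exterior density is sufficient, whatever the ratio $\Lambda/\lambda$.

\begin{cor}
Condition \eqref{W} holds at $\xi_0$ if
\[
\int_0^1\Bigl(\frac{|B_r\setminus\Omega|}{|B_r|}\Bigr)^{1/\alpha_0}\frac{dr}r=\infty .
\]
If $\liminf_{r\to0}|B_r\setminus\Omega|/|B_r|>0$ and $\psi$ is H\"older continuous at $\xi_0$, then so is every solution $u\in C(\overline\Omega)$ of \eqref{D}.
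\end{cor}

\begin{proof}
Lemma \ref{weak}, \eqref{had} and scaling give $|B_r\setminus\Omega|/|B_r|\le C\bigl(r^{2-\beta}\Cp(\overline B_r\setminus\Omega)\bigr)^{\alpha_0}$. For the second claim take $R=\sqrt r$ in \eqref{mod}.
\end{proof}

At a characteristic point of a $C^1$ domain the exterior density may vanish, and a finer analysis is needed. Translate the point to the origin, so that the tangent plane is $\{t=0\}$. The automorphism $(x,y,t)\mapsto(x,-y,-t)$ preserves $\rho$ and $\Cp$. So it is enough to consider sets given near $0$ by
\begin{equation}\label{graph}
\Omega=\{t>g(z)\},\qquad g\text{ continuous},\quad g(0)=0 .
\end{equation}
The slice of the complement at height $-r^2$ is
\[
\Sigma_r=\{z\in\R^{2n}:\ |z|\le r,\ g(z)\ge-r^2\}.
\]
For $F$ independent of $\xi$ and $a>0$, define its Euclidean local capacity by
\[
e_a(r)=\inf\Bigl\{\inf_{|z|<r}V\ :\ V\ge0\text{ and }F(D^2V)\ge0\text{ in }\{|z|<2r\},\ \ V\ge a\text{ on }\Sigma_r\Bigr\}.
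\]
Define $e_{-a}$ by duality, and write $e(r)$ when $F=\PP^+$ and $a=1$.

\begin{thm}\label{slices}
Assume \eqref{graph}. Let $F$ be independent of $\xi$ and let $H=0$. There are a constant $C$ and a power of two $R$, depending only on $n,\lambda,\Lambda$, such that
\[
c_a(r)\le e_a(r)\le Cc_a(Rr)
\]
for all $a\ne0$ and all $r$ close to $0$. Hence the origin is regular for $F$ if and only if $\sum e_a(2^{-k})=\infty$ for all $a\ne0$. Also, \eqref{W} holds at the origin if and only if $\sum e(2^{-k})=\infty$.
\end{thm}

\begin{proof}
The last two claims follow from the inequalities, by Theorem \ref{wiener} and Lemma \ref{equiv}. To prove the inequalities we may assume $a>0$.

A Euclidean sub- or supersolution $V(z)$, regarded as a function on $\Hn$, is a sub- or supersolution of $F(D_H^2V)=0$. Indeed, if $\zeta$ is a test function at $\xi$, then $z'\mapsto\zeta(\xi\circ(z',0))$ has Hessian $D_H^2\zeta(\xi)$ at $0$. Since $\overline B_r\setminus\Omega\subset\Sigma_r\times\R$, the first inequality follows.

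For the second we rescale to $r=1$, which preserves \eqref{F}. Let $R\ge16$, and let $v$ be admissible for $c_a(R)$, with $v>a$ on $\overline B_R\setminus\Omega$. This set contains $\Sigma_1\times[-R^2/2,-1]$. Choose a finite union $\Sigma'$ of closed balls such that
\[
\Sigma_1\subset\Sigma'\subset\{|z|<9/8\},\qquad v>a\ \text{ on }\Sigma'\times[-R^2/2,-1].
\]
Let $V$ solve $F(D^2V)=0$ in $\{|z|<2\}\setminus\Sigma'$, with $V=a$ on $\Sigma'$ and $V=0$ on $\{|z|=2\}$. It exists and is continuous, by Perron's method and the Euclidean exterior sphere condition. As in Lemma \ref{pot}, it is a supersolution in $\{|z|<2\}$. Thus $m:=\inf_{|z|<1}V\ge e_a(1)$. As in \eqref{sphere}, $V\le Cm$ on $\{|z|=\frac54\}$. By the maximum principle the same bound holds for $\frac54\le|z|\le2$.

Let $W=(V-v)^+$ on the cylinder $\{|z|\le2\}\times[-R^2/2,-1]$. It vanishes near $\Sigma'\times[-R^2/2,-1]$. So Lemma \ref{diff} gives $\PP^-(D_H^2W)\le0$ in the interior of the cylinder. Moreover $W\le V$, and $W=0$ on the lateral boundary.

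Put $t_*=-R^2/4$ and $T=R^2/8$. We apply Theorem \ref{harnack} to the pair $W\le V$ in the balls $B_2((0,t_0))$ with $|t_0-t_*|\le T$. Together with the bound for $V$, this gives
\[
W\le C_7m\qquad\text{on }\ \mathcal C=\{|z|\le2,\ |t-t_*|\le T\},
\]
with $C_7$ independent of $R$.

We now improve this bound in the middle of $\mathcal C$. Since $D_H^2t=0$ and $|\nabla_Ht|^2=4|z|^2$, the function
\[
b=T^{-2}\Bigl((t-t_*)^2+\frac{8\Lambda}{n\lambda}(4-|z|^2)\Bigr)
\]
satisfies $\PP^-(D_H^2b)\ge0$ in $\mathcal C$. It is nonnegative, and at least $1$ on the two bases. By comparison, $W\le C_7mb$ in $\mathcal C$.

Fix $R$ so large that $C_7b\le\frac12$ in $B_1((0,t_*))$. In this ball $v\ge V-W\ge m/2$. Its centre has norm $R/2$, so \eqref{chain} gives $m\le C\inf_{B_R}v$, as required.
\end{proof}

Let $\omega$ be a continuous, increasing, concave function on $[0,\infty)$ with $\omega(0)=0$. A domain is of class $C^{1,\omega}$ if it is of class $C^1$ in the Euclidean sense and its unit normal has modulus of continuity a multiple of $\omega$.

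\begin{thm}\label{sharp}
Let $\gamma=(2n-1)\Lambda/\lambda-1$.
\begin{itemize}
\item[(i)] Suppose that $\int_0^1(s/\omega(s))^{\gamma/2}\,ds/s=\infty$. Then in every bounded $C^{1,\omega}$ domain, problem \eqref{D} has a solution in $C(\overline\Omega)$ for every $\psi\in C(\partial\Omega)$ and all continuous $F,H$ satisfying \eqref{F}, \eqref{H}.
\item[(ii)] Suppose that the integral is finite. Then there are a bounded $C^{1,\omega}$ domain and a smooth datum $\psi$ for which \eqref{D}, with $F=\PP^+$ and $H=0$, has no solution in $C(\overline\Omega)$.
\end{itemize}
\end{thm}

\begin{proof}
\emph{First step: the model $g(z)=-C_0|z|\omega(|z|)$, with $C_0>0$.}
In $\R^{2n}\setminus\{0\}$ the equation $\PP^+(D^2V)=0$ is solved by $|z|^{-\gamma}$ if $\gamma>0$, and by $-\log|z|$ if $\gamma=0$. Suppose that $\Sigma_r$ is the centred ball of radius $s\le r$. Comparison with these solutions gives
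\[
e(r)=\frac{1-2^{-\gamma}}{(r/s)^\gamma-2^{-\gamma}}\quad(\gamma>0),\qquad e(r)=\frac{\log2}{\log(2r/s)}\quad(\gamma=0).
\]
In the model, $\Sigma_r$ has radius $\min(r,s(r))$, where $s=s(r)$ is defined by $C_0s\,\omega(s)=r^2$. By concavity, $s/\omega(s)$ is nondecreasing, and $\log s\mapsto\log r$ is bi-Lipschitz.

If $\gamma>0$, then for $r$ close to $0$ the number $e(r)$ is comparable to
\[
(s/r)^\gamma=\bigl(s/(C_0\omega(s))\bigr)^{\gamma/2}.
\]
So $\sum e(2^{-k})=\infty$ if and only if \eqref{omega} holds. If $\gamma=0$, we use that $s(r)\ge r^2$ for $r$ close to $0$. Then $e(2^{-k})\ge1/(k+1)$ for large $k$, and both the series and the integral diverge. By Theorem \ref{slices}, for every $C_0$ the model satisfies \eqref{W} at the origin if and only if \eqref{omega} holds.

\medskip\noindent\emph{Second step: proof of (i).}
At non-characteristic points \eqref{W} holds by Lemmas \ref{ball} and \ref{equiv}. Left translations are affine, so they preserve the class $C^{1,\omega}$. At a characteristic point we may therefore assume \eqref{graph}, with $|\nabla g(z)|\le C_0\omega(|z|)$. Then $g(z)\ge-C_0|z|\omega(|z|)$, so near $0$ the complement of $\Omega$ contains the complement of the model. Thus \eqref{W} holds at every boundary point, and Theorem \ref{main} applies.

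\medskip\noindent\emph{Third step: proof of (ii).}
Let $g(z)=-\int_0^{|z|}\omega(s)\,ds$. By concavity, its gradient $-\omega(|z|)z/|z|$ has modulus $3\omega$, and $g(z)\le-\frac12|z|\omega(|z|)$. Take a bounded $C^{1,\omega}$ domain which coincides with $\{t>g(z)\}$ near $0$. Near $0$ its complement is contained in that of the model with $C_0=\frac12$. So \eqref{W} fails at the origin, and $\sum c(2^{-k})<\infty$. The third step in the proof of Theorem \ref{wiener} provides the smooth datum.
\end{proof}

\begin{exa}
All bounded $C^{1,1}$ domains satisfy \eqref{W}, for every $\Lambda/\lambda$. In particular, both the exterior Heisenberg ball and the degeneracy of $H$ can be removed from the existence statement of \cite[Theorem 4.5]{CT}.

If $\omega(s)=s\,|\log s|^{\theta}$ near $0$, with $\theta\ge0$, then \eqref{omega} holds exactly when $\theta\gamma\le2$. So different ellipticity ratios have different classes of regular domains, even among domains which are $C^{1,\alpha}$ for all $\alpha<1$. In $\mathbb H^1$ every $C^1$ domain satisfies \eqref{W} when $\lambda=\Lambda$, and this fails as soon as $\Lambda>\lambda$.
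\end{exa}

\end{document}
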